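\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\renewcommand{\vec}[1]{{\bf #1}}
\newcommand{\Dso}{|\nabla|}
\newcommand{\Ds}[1]{|\nabla|^{#1}}
\newcommand{\aleq}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\scpr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
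\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Large half-wave maps into the hyperbolic plane]{On large half-wave maps into the hyperbolic plane in dimension $\lowercase{d}=1$: global regularity and soliton resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the energy-critical half-wave map equation
\[
\partial_t\vec u=\vec u\wedge_\eta\Dso\vec u\quad\text{in $\R\times\R$}
\]
for maps into the hyperbolic plane. Smooth data of any size have global smooth solutions, and the flow extends continuously to all maps of finite energy, bounded or not. Every solution of finite energy and mass resolves, without radiation, into solitons which are faster than linear waves. The Lax operator of this equation is not self-adjoint in $L^2$. We use a Wiener--Hopf gauge to turn it into the inverse of the Lax operator of a sphere-valued map.
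\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In \cite{GL18} G\'erard and Lenzmann found a Lax pair for the one-dimensional half-wave map equation with two targets: the sphere $\Sp^2$ and the hyperbolic plane
\[
\Hy^2=\{\vec a\in\R^3:\ \scpr{\vec a}{\vec a}_\eta=-1,\ a^3>0\},\qquad \eta=\diag(1,1,-1).
\]
With $\vec a\wedge_\eta\vec b:=\eta(\vec a\wedge\vec b)$ the hyperbolic equation for $\vec u:\R\times\R\to\Hy^2$ is
\begin{equation}\label{eq:hwm}
\begin{cases}
\partial_t\vec u=\vec u\wedge_\eta\Dso\vec u\quad&\text{in $\R\times\R$},\\
\vec u(0)=\vec u_0&\text{in $\R$}.
\end{cases}
\end{equation}
Its Hamiltonian is
\[
E(\vec u)=\frac12\int_\R\scpr{\vec u}{\Dso\vec u}_\eta=\frac1{2\pi}\iint_{\R^2}\frac{\cosh\dist(\vec u(x),\vec u(y))-1}{|x-y|^2}\,dx\,dy .
\]
It is invariant under the scaling $\vec u(\lambda t,\lambda x)$ of \eqref{eq:hwm}, so $d=1$ is the energy-critical dimension.

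For energy-critical \emph{wave} maps into $\Hy^2$ it is known that solutions of any size are globally regular and scatter \cite{KrSc12,ST10,Tao09}. We settle the corresponding problem for half-wave maps: global regularity holds, and scattering fails for every nonconstant solution of finite mass. Our first result is the following, where $H^\infty=\bigcap_kH^k(\R)$.

\begin{theorem}[Global regularity]\label{th:reg}
Let $\vec p\in\Hy^2$ and $\vec u_0:\R\to\Hy^2$ with $\vec u_0-\vec p\in H^\infty$. Then \eqref{eq:hwm} has a solution $\vec u\in C^\infty(\R\times\R,\Hy^2)$ with $\vec u-\vec p\in C(\R,H^k)$ for all $k$. On every interval $[-t_0,t_0]$ it is the only $\Hy^2$-valued solution with $\vec u-\vec p\in C([-t_0,t_0],H^2)$.

If $\vec u_0-\vec p$ is a Schwartz function, then $\vec u(\R\times\R)$ is a bounded subset of $\Hy^2$.
\end{theorem}

Let $\cE$ be the set of measurable $\vec u:\R\to\Hy^2$ with $E(\vec u)<\infty$. Such maps need not be bounded, but they belong to $L^1(\nu)$, where $d\nu=\frac{dx}{1+x^2}$. We say that $\vec u_n\to\vec u$ in $\cE$ if $\vec u_n\to\vec u$ in $L^1(\nu)$ and $E(\vec u_n)\to E(\vec u)$. A curve $\vec u\in C(\R,\cE)$ is a \emph{weak solution} if for all $\varphi\in C_c^\infty(\R)$, in the sense of distributions in $t$,
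\begin{equation}\label{eq:weak}
\frac d{dt}\int_\R\varphi\,\vec u=-\frac1{2\pi}\iint_{\R^2}\frac{(\varphi(x)-\varphi(y))\ \vec u(x)\wedge_\eta\vec u(y)}{|x-y|^2}\,dx\,dy .
\end{equation}
The integral converges absolutely, see \eqref{eq:weakbound}. For smooth maps \eqref{eq:weak} is \eqref{eq:hwm}.

\begin{theorem}[Well-posedness in the energy space]\label{th:wp}
There is exactly one continuous map $\Phi:\R\times\cE\to\cE$ that extends the solutions of Theorem~\ref{th:reg}. For every $\vec u_0\in\cE$ the curve $t\mapsto\Phi_t\vec u_0$ is a weak solution, $E(\Phi_t\vec u_0)=E(\vec u_0)$, and $\Phi_{t+s}=\Phi_s\circ\Phi_t$.
\end{theorem}

To describe the long-time behavior we need the traveling waves. Let $|v|>1$, let $B$ be a Blaschke product of degree $m\geq1$ in the upper half-plane, and set
\begin{equation}\label{eq:soliton}
\vec Q=\big(\sqrt{v^2-1}\,\Re B,\ -\sgn(v)\sqrt{v^2-1}\,\Im B,\ |v|\big).
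\end{equation}
From $\Dso B=-iB'$ one checks that $\vec Q(x-vt)$ solves \eqref{eq:hwm} and that $E(\vec Q)=\pi m(v^2-1)$. We call $\vec Q$, and its images under orientation preserving isometries of $\Hy^2$, \emph{solitons of velocity $v$ and degree $m$}. They are the continuation to $|v|>1$ of the sphere-valued profiles of Lenzmann--Schikorra \cite{LS18}.

Denote by $\cE_{\vec p}$ the set of $\vec u\in\cE$ of finite \emph{mass}, $\int_\R(\cosh\dist(\vec u,\vec p)-1)<\infty$. For bounded maps this means $\vec u-\vec p\in H^{1/2}$. Let $\psi=\exp_{\vec p}^{-1}:\Hy^2\to\R^2$ be normal coordinates.

\begin{theorem}[Soliton resolution]\label{th:res}
Let $\vec u_0\in\cE_{\vec p}$ and $\vec u(t)=\Phi_t\vec u_0$. Then $\vec u(t)\in\cE_{\vec p}$ for all $t$, and there is an at most countable family of solitons $\vec Q_j$, with $\vec Q_j(\infty)=\vec p$ and distinct velocities $|v_j|>1$, such that $E(\vec u_0)=\sum_jE(\vec Q_j)$ and
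\[
\lim_{n\to\infty}\ \limsup_{t\to\pm\infty}\Big\|\psi(\vec u(t))-\sum_{j\leq n}\psi\big(\vec Q_j(\cdot-v_jt)\big)\Big\|_{H^{1/2}(\R)}=0 .
\]
The solitons for $t\to+\infty$ and $t\to-\infty$ are the same.
\end{theorem}

Linear waves move with speed one. By Theorem~\ref{th:res} no energy remains in such waves, however small the data. Two things are not claimed. The uniqueness in Theorem~\ref{th:wp} is that of the flow, not among all weak solutions, and Theorem~\ref{th:res} does not cover infinite mass.

The half-wave map equation was introduced in \cite{ZS15,LS18}. In higher dimensions Krieger--Sire \cite{KS18} reduced it to a wave equation, which led to global results for small data \cite{KK21,Liu21,Mar24}. Reyes Farina--Schikorra \cite{RFS24} reached the critical Sobolev space for $d\geq4$, and single out $d=1$ as the most interesting case. The hyperbolic target is treated in \cite{Liu21} for small data in high dimensions, and in \cite{RF24} as regards uniqueness.

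For $d=1$ and the target $\Sp^2$, Liu \cite{Liu23} constructed weak solutions. G\'erard--Lenzmann adapted the explicit formula of \cite{Ge23} to prove global existence for rational data, and soliton resolution for those with simple spectrum \cite{GL25}. They then constructed the flow in $H^{1/2}$ on the circle \cite{GL26}, where persistence of higher regularity is posed as an open problem. Tang--Tian \cite{TT26} constructed the $H^{1/2}$-flow on the line, and proved soliton resolution when the spectrum is simple and satisfies a summability condition. The arguments of \cite{GL25,GL26,TT26} use that the target is compact and that the Lax operator is a self-adjoint contraction. Neither holds for $\Hy^2$. We are not aware of an earlier global existence theory for \eqref{eq:hwm}, even for small or rational data.

We identify $\vec u$ with a positive matrix function $M$ and work in the weighted space $L^2(M)$. There the Lax operator $T$ is self-adjoint, and $E(\vec u)=\pi\Tr(T^2-1)$. The Wiener--Hopf factorization $M=G^*G$ (cf.\ \cite{WM57}) provides a gauge in which $T$ is the \emph{inverse} of the Toeplitz operator of a map $W:\R\to\Sp^2$. Thus the velocities in $(-1,1)$ that belong to $W$ are replaced by their reciprocals.

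Several tools are borrowed. Deforming the position operator $X$ to $X+tT$ goes back to \cite{Ge23,GL25}. Reducing energy conservation to a Wold decomposition is the stability principle of \cite{GL26}, see also \cite{TT26}. The limit in a moving frame in Lemma~\ref{la:limit} follows Gassot--G\'erard--Miller \cite{GGM26} and \cite{TT26}. The operator $\Pi-\Pi^\dagger$ below is a weighted version of the Kerzman--Stein operator \cite{KeSt78}, and the regularity proof is a positive commutator argument in the spirit of Mourre \cite{Mo81}.

{\bf Outline.} In Section~\ref{s:trace} we express the energy as a trace. In Section~\ref{s:gauge} we construct the gauge and with it the flow on $\cE$. Section~\ref{s:mass} gives an explicit formula for data of finite mass. In Section~\ref{s:apriori} we estimate higher Sobolev norms and prove Theorems~\ref{th:reg} and~\ref{th:wp}. Theorem~\ref{th:res} is proved in Section~\ref{s:res}. Standard facts are collected in the appendices.

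{\bf Notation:} Elements of $\R^3$ are bold-faced. Scalar products are linear in the first entry, and $|\cdot|$ is the Frobenius norm on matrices. The Fourier transform is unitary. The Hardy space $L^2_+$ consists of the $f\in L^2(\R,\C^2)$ with $\hat f=0$ on $(-\infty,0)$, and $\Pi$ is the orthogonal projection onto it. We write $T_Wf=\Pi(Wf)$ and $H^s_+=H^s\cap L^2_+$. Operators act on matrix functions column by column. For $z\in\C_+$ we set
\[
r_z(x):=\frac1{x-\bar z}.
\]

\section{The energy as a trace}\label{s:trace}
For $\vec a\in\R^3$ set
\[
M_{\vec a}=\begin{pmatrix}a^3&a^1-ia^2\\a^1+ia^2&a^3\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad U_{\vec a}=JM_{\vec a}.
\]
Then $U_{\vec a\wedge_\eta\vec b}=-\frac i2[U_{\vec a},U_{\vec b}]$. The map $\vec a\mapsto M_{\vec a}$ identifies $\Hy^2$ with the set of positive matrices $M$ satisfying $MJM=J$. For $\vec a,\vec b\in\Hy^2$ we have $\tr(M_{\vec a}M_{\vec b}^{-1})=2\cosh\dist(\vec a,\vec b)$, hence
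\begin{equation}\label{eq:dist}
\big|M_{\vec a}^{-1/2}(M_{\vec a}-M_{\vec b})M_{\vec b}^{-1/2}\big|^2=4\big(\cosh\dist(\vec a,\vec b)-1\big).
\end{equation}
The orientation preserving isometries are $U\mapsto gUg^{-1}$ with $g\in SU(1,1)$. All constructions in this section and the next are covariant under them. For a map $\vec u$ we write $M=M_{\vec u}$ and $U=U_{\vec u}$.

The Cayley transform takes $\R$ to the circle and $\nu$ to a multiple of arc length, and it preserves $|x-y|^{-2}dx\,dy$. So for $\vec u\in\cE$, Fubini's theorem gives a $y$ with $\cosh\dist(\vec u,\vec u(y))\in L^1(\nu)$, and thus $\vec u\in L^1(\nu)$. Moreover
\[
[U(x),U(y)]=M(x)^{-1}(M(y)-M(x))-M(y)^{-1}(M(x)-M(y)).
\]
By \eqref{eq:dist} and Cauchy--Schwarz we get, for $\varphi\in C^1(\R)$ vanishing at infinity,
\begin{equation}\label{eq:weakbound}
\iint\frac{|\varphi(x)-\varphi(y)|\,|[U(x),U(y)]|}{|x-y|^2}\,dx\,dy\aleq E(\vec u)^{\frac12}\|\vec u\|_{L^1(\nu)}\|(1+x^2)\varphi'\|_{L^\infty}.
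\end{equation}

Now let $\vec u\in L^1(\nu)$ be any map into $\Hy^2$. On the weighted space $L^2(M)$ we use the forms
\[
\scpr fg_M=\int_\R\scpr{Mf}g,\qquad\scpr fg_J=\int_\R\scpr{Jf}g=\scpr{Uf}g_M .
\]
Adjoints for $\scpr\cdot\cdot_M$ are denoted by $\dagger$. Since $U^2=1$, multiplication by $U$ is self-adjoint and unitary on $L^2(M)$.

Let $\cD$ be the space of $f$ such that $(x+i)f$ is smooth on the circle $\R\cup\{\infty\}$. It is dense in $L^2(M)$ and invariant under $\Pi$. Let $\cH=\cH_{\vec u}$ be the closure of $\Pi\cD$ in $L^2(M)$. This is also the closed span of the functions $r_ze$ with $z\in\C_+$, $e\in\C^2$. Define the self-adjoint contraction $L=L_{\vec u}$ on $\cH$ by
\[
\scpr{Lf}g_M=\scpr fg_J,\qquad f,g\in\cH .
\]

\begin{lemma}\label{la:trace}
We have $E(\vec u)<\infty$ if and only if $L$ is invertible and $L^{-2}-1$ is of trace class. In this case $\Pi$ extends to $L^2(M)$ with norm at most $1+\sqrt{2E(\vec u)/\pi}$, the operator $T:=L^{-1}$ equals $\Pi U|_{\cH}$, and
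\begin{equation}\label{eq:trace}
T^2\geq1,\qquad E(\vec u)=\pi\Tr(T^2-1).
\end{equation}
\end{lemma}

The boundedness of $\Pi$ is an instance of the theory of matrix weights \cite{TV97}, but we do not need that theory.

\begin{proof}
For $f,g\in\cD$ we have
\begin{equation}\label{eq:b}
\begin{split}
b(f,g)&:=\scpr{\Pi f}g_M-\scpr f{\Pi g}_M\\
&=\frac1{2\pi i}\,\mathrm{p.v.}\!\iint\frac{\scpr{(M(x)-M(y))f(y)}{g(x)}}{y-x}\,dy\,dx .
\end{split}
\end{equation}
To justify this, pass to the circle, where $M$ is integrable and the truncated Hilbert transforms of a smooth function converge uniformly. By \eqref{eq:dist}, if $E(\vec u)<\infty$ then $b$ is the form of a Hilbert--Schmidt operator $\mathsf b$ on $L^2(M)$ with
\begin{equation}\label{eq:bHS}
\|\mathsf b\|_{HS}^2=\tfrac2\pi E(\vec u).
\end{equation}
Conversely, suppose $b$ is the form of a Hilbert--Schmidt operator. Testing with disjointly supported functions identifies its kernel, and $E(\vec u)<\infty$ follows.

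Each of the two conditions in the lemma implies that $\Pi$ is bounded. If $E(\vec u)<\infty$, use $\|\Pi f\|_M^2=\scpr f{\Pi f}_M+b(f,\Pi f)$, which also gives the stated bound. If $L$ is invertible, use $\scpr{L\Pi f}g_M=\scpr fg_J$ for $g\in\Pi\cD$, which gives $\|L\Pi f\|_M\leq\|f\|_M$.

So we may assume that $\Pi$ is a bounded projection onto $\cH$. It is symmetric for $\scpr\cdot\cdot_J$, that is, $\Pi^\dagger=U\Pi U$. With $T:=\Pi U|_\cH$ we have $\scpr{LTf}g_M=\scpr{Uf}g_J=\scpr fg_M$ on $\cH$. Hence $L$ is invertible with inverse $T$. In the decomposition $\cH\oplus\cH^\perp$,
\begin{equation}\label{eq:block}
\Pi=\begin{pmatrix}1&Y\\0&0\end{pmatrix},\qquad\mathsf b=\Pi-\Pi^\dagger=\begin{pmatrix}0&Y\\-Y^\dagger&0\end{pmatrix},\qquad T^2=\Pi\Pi^\dagger|_\cH=1+YY^\dagger .
\end{equation}
Thus $\|\mathsf b\|_{HS}^2=2\Tr(T^2-1)$, and we conclude with \eqref{eq:bHS}.
\end{proof}

Let $\vec u\in\cE$. The formula $2\pi i\scpr{Jf(z)}e=\scpr f{r_ze}_J$ extends each $f\in\cH$ holomorphically to $\C_+$. The extension determines $f$, because $L$ is injective.

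Let $X$ be multiplication by $x$ in $\cH$, with domain $\dom X=r_z\cH$, which does not depend on $z$. It is closed, densely defined and symmetric for both forms. We have $(X-\bar z)^{-1}=r_z$ and, by density of $\Pi\cD$,
\begin{equation}\label{eq:ranX}
\ran(X-z)=\{f\in\cH:f(z)=0\},\qquad z\in\C_+ .
\end{equation}
Since $\overline{r_z}\,e\in\ker\Pi$ is $J$-orthogonal to $\cH$, we also have
\begin{equation}\label{eq:meanzero}
f\in L^1\quad\text{and}\quad\int_\R f=0\qquad\text{for all $f\in\dom X$}.
\end{equation}

\section{The Wiener--Hopf gauge and the flow}\label{s:gauge}
Fix $\vec u_0\in\cE$, and let $M,U,\cH,L,T,X$ be the associated objects. For $t\in\R$ set
\[
X_t:=X+tT .
\]
This operator is symmetric for both forms, because $\scpr{Tf}g_J=\scpr fg_M$. Bounded self-adjoint perturbations do not change deficiency indices. So for $z\in\C_+$ the operator $X_t-\bar z$ is invertible and $\ran(X_t-z)$ has codimension two.

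\begin{lemma}\label{la:wold}
There are a unitary $\cV_t:\cH\to L^2_+$ and a Hermitian matrix function $W_t$ with $W_t^2=1$ such that $\cV_tX_t\cV_t^{-1}$ is multiplication by $x$ and $\cV_tL\cV_t^{-1}=T_{W_t}$.
\end{lemma}
\begin{proof}
Let $Z=(X_t-i)(X_t+i)^{-1}$. This is an isometry for both forms, so $Z^\dagger Z=1$ and $Z^\dagger LZ=L$. The operator $K:=1-L^2$ is of trace class by Lemma~\ref{la:trace}, and
\[
K-Z^\dagger KZ=Z^\dagger L(1-ZZ^\dagger)LZ\geq0 .
\]
On $\cH_\infty:=\bigcap_n\ran Z^n$ the operator $Z$ is unitary. Summing over an orthonormal basis of $\cH_\infty$, the left-hand side contributes zero. Hence $(1-ZZ^\dagger)LZ=0$ on $\cH_\infty$, that is, $LZ=ZL$ on $\cH_\infty$. Therefore $L\cH_\infty=Z^nL\cH_\infty$ for all $n$, and $L\cH_\infty\subset\cH_\infty$.

So $\cH_\infty$ reduces $L$, $T$ and $X_t$, and $X=X_t-tT$ is self-adjoint on it. Every $f\in\cH_\infty$ then lies in $\ran(X-z)$ for all $z\in\C_+$, and $f=0$ by \eqref{eq:ranX}.

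Lemma~\ref{la:shift} now gives $\cV_t$ and a Hermitian $W_t$ with $W_t^2\leq1$. We have $0\leq T_{1-W_t^2}\leq1-T_{W_t}^2$, and the right-hand side is compact. Hence $W_t^2=1$.
\end{proof}

For $z\in\C_+$ the operator $1+tr_zT$ is invertible on $\cH$, and
\begin{equation}\label{eq:resolvents}
(1+tr_zT)^{-1}=1-t(X_t-\bar z)^{-1}T,\qquad(1+tr_zT)^{-1}r_z=(X_t-\bar z)^{-1}.
\end{equation}
For $e\in\C^2$ we define $k^t_ze\in\cH$ by
\begin{equation}\label{eq:k}
(1+tr_zT)\,k^t_ze=r_ze .
\end{equation}

\begin{proposition}[Gauge]\label{pr:gauge}
There is a matrix function $G_t\in L^2(\nu)$ with $\cV_tk^t_ze=r_zG_te$ for all $z,e$. It satisfies
\begin{equation}\label{eq:GWG}
G_t^*W_tG_t=J,\qquad W_t=G_tJG_t^*,\qquad|\det G_t|=1 .
\end{equation}
The formula $M_{\vec u(t)}:=G_t^*G_t$ defines a map $\vec u(t)\in\cE$ with $E(\vec u(t))=E(\vec u_0)$ and $\vec u(0)=\vec u_0$. The operator $f\mapsto\cV_t^{-1}(G_tf)$ is unitary from $\cH_{\vec u(t)}$ onto $\cH$. It takes $X$ to $X_t$ and $L_{\vec u(t)}$ to $L$.
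\end{proposition}

By \eqref{eq:GWG} the involution $W_t$ has trace zero, so it is a map into $\Sp^2$ written with Pauli matrices.

\begin{proof}
\underline{Definition of $G_t$.} From $k^t_we=r_w(e-tTk^t_we)$ and $r_z-r_w=(\bar z-\bar w)r_zr_w$ we obtain
\[
(\bar z-\bar w)\,r_zk^t_we=(1+tr_zT)(k^t_ze-k^t_we).
\]
By \eqref{eq:resolvents} this means $k^t_ze-k^t_we=(\bar z-\bar w)(X_t-\bar z)^{-1}k^t_we$. Applying $\cV_t$ we see that $G_te:=(x-\bar z)\cV_tk^t_ze$ does not depend on $z$.

\underline{As for \eqref{eq:GWG}.} Let $k=k^t_ze$ and $k'=k^t_ze'$. Since $(x-\bar z)k=e-tTk$, we have pointwise
\[
(z-\bar z)\scpr{Jk}{k'}=\scpr{J(e-tTk)}{k'}-\scpr{Jk}{e'-tTk'} .
\]
After integration the terms containing $T$ cancel. In the other two we may replace $k,k'$ by $r_ze,r_ze'$, because $k-r_ze$ and $k'-r_ze'$ lie in $\dom X$ and \eqref{eq:meanzero} applies. Hence
\begin{equation}\label{eq:kk}
\scpr k{k'}_J=\scpr{r_ze}{r_ze'}_J .
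\end{equation}
The left-hand side equals $\int|r_z|^2\scpr{G_t^*W_tG_te}{e'}$. So $G_t^*W_tG_t$ and $J$ have the same Poisson integral and are equal. The rest of \eqref{eq:GWG} follows from $W_t^2=1$. Consequently $G_t^*G_t$ is positive and $G_t^*G_tJG_t^*G_t=J$. Thus $\vec u(t)$ is a map into $\Hy^2$, and it lies in $L^1(\nu)$.

\underline{The unitary equivalence.} The map $f\mapsto\cV_t^{-1}(G_tf)$ is an isometry from $\cH_{\vec u(t)}$ into $\cH$, and it sends $r_ze$ to $k^t_ze$. For $f\in\dom X$,
\[
\scpr{(X_t-z)f}{k}_J=\int\scpr{Jf}{(x-\bar z)k+tTk}=\int\scpr{Jf}e=0 .
\]
By \eqref{eq:kk} the space $Lk^t_z\C^2$ has dimension two, so it is the orthogonal complement of $\ran(X_t-z)$. If $g\in\cH$ is orthogonal to all $k^t_ze$, then $Tg\in\ran(X_t-z)$ for every $z$. Then $\cV_tTg$ vanishes in $\C_+$, and $g=0$. So the isometry is onto.

It takes $r_z$ to $(X_t-\bar z)^{-1}$, and by \eqref{eq:GWG} it takes $L_{\vec u(t)}$ to $L$. Lemma~\ref{la:trace} now shows that $\vec u(t)\in\cE$ and $E(\vec u(t))=E(\vec u_0)$. Finally,
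\begin{equation}\label{eq:poisson}
\int_\R|r_z|^2\scpr{M_{\vec u(t)}e}e=\|k^t_ze\|_M^2 ,
\end{equation}
so $\vec u(t)$ does not depend on the choice of $\cV_t$, and $\vec u(0)=\vec u_0$.
\end{proof}

We set $\Phi_t\vec u_0:=\vec u(t)$.

\begin{proposition}\label{pr:flow}
The map $\Phi:\R\times\cE\to\cE$ is continuous, $\Phi_{t+s}=\Phi_s\circ\Phi_t$, and $t\mapsto\Phi_t\vec u_0$ is a weak solution.
\end{proposition}
\begin{proof}
\underline{Group property.} Consider the solution of \eqref{eq:k} for the datum $\vec u(t)$ and the time $s$. Let $k\in\cH$ be its image under the unitary of Proposition~\ref{pr:gauge}. Then $k+s(X_t-\bar z)^{-1}Tk=k^t_ze$. Applying $1+tr_zT$ gives $k=k_z^{t+s}e$, and we conclude with \eqref{eq:poisson}.

\underline{Continuity.} Let $\vec u_n\to\vec u_0$ in $\cE$ and $t_n\to t$. Then $M_n^{1/2}\to M^{1/2}$ in $L^2(\nu)$. The operators $\Pi_n:=M_n^{1/2}\Pi M_n^{-1/2}$ are uniformly bounded on $L^2$ by Lemma~\ref{la:trace}. They converge strongly to $M^{1/2}\Pi M^{-1/2}$, because for $f\in\cD$ both $M_n^{1/2}f$ and $\Pi_nM_n^{1/2}f=M_n^{1/2}\Pi f$ converge in $L^2$.

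Since $M_n^{1/2}U_nM_n^{-1/2}=J$, for large $\Im z$ the solution $k_n$ of \eqref{eq:k} for $(\vec u_n,t_n)$ is given by
\[
M_n^{1/2}k_n=\sum_{\ell\geq0}(-t_nr_z\Pi_nJ)^\ell M_n^{1/2}r_ze ,
\]
and this converges to $M^{1/2}k_z^te$ in $L^2$. By \eqref{eq:poisson} the Poisson integrals of $\Phi_{t_n}\vec u_n$ converge to that of $\Phi_t\vec u_0$ in a half-plane. In particular the sequence is bounded in $L^1(\nu)$. By Lemma~\ref{la:compact} it is precompact there, and its only possible limit is $\Phi_t\vec u_0$. The energies converge because they are conserved.

\underline{The equation.} Write $r=r_z$ and $\varphi=|r|^2$. The right-hand side of \eqref{eq:poisson} is smooth in $t$. By the group property it is enough to compute its derivative at $t=0$, which is $-2\Re\scpr{rT(re)}{re}_M$. We have
\[
T(re)=U\Pi^\dagger(re)=Ure-U\mathsf b(re),
\]
and $\scpr{rUre}{re}_M=\scpr{Je}e\int r|r|^2$ is purely imaginary. So by \eqref{eq:b} the derivative equals
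\[
2\Re\scpr{\mathsf b(re)}{U\varphi e}_M=2\Re\frac1{2\pi i}\iint\frac{\varphi(x)r(y)\,\omega(x,y)}{y-x}\,dy\,dx,
\]
where $\omega(x,y)=\scpr{(J-M(x)JM(y))e}e=\overline{\omega(y,x)}$. We exchange $x$ and $y$ in the conjugate term and use
\[
\varphi(x)r(y)+\varphi(y)\overline{r(x)}=\varphi(x)\varphi(y)(x+y-2\Re z)=\frac{\varphi(x)-\varphi(y)}{y-x}.
\]
The derivative becomes
\[
\frac1{2\pi i}\iint\frac{(\varphi(x)-\varphi(y))\,\omega(x,y)}{|x-y|^2}=\frac i{4\pi}\iint\frac{(\varphi(x)-\varphi(y))\scpr{J[U(x),U(y)]e}e}{|x-y|^2}.
\]
This is \eqref{eq:weak} for every Poisson kernel $\varphi$. By superposition, \eqref{eq:weak} holds for the Poisson regularizations $\varphi_\eps$ of any $\varphi\in C_c^\infty$. Since $(1+x^2)(|\varphi_\eps-\varphi|+|\varphi_\eps'-\varphi'|)\to0$ uniformly, \eqref{eq:weakbound} allows us to pass to the limit.
\end{proof}

\section{An explicit formula for data of finite mass}\label{s:mass}
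From now on $\vec u_0\in\cE_{\vec p}$. After an isometry we may assume $\vec p=(0,0,1)$, so that $M_{\vec p}=1$. We use the operators $A$ and $I_+$ on $L^2_+$ from Appendix~\ref{s:hardy}.

Let $G=G_0$ and $W=W_0$. By Proposition~\ref{pr:gauge}, $\cV_0$ is multiplication by $G$. We are still free to multiply $G$ from the left by a constant unitary matrix.

\begin{lemma}\label{la:G}
We can arrange that $G=1+\gamma$ with $\gamma\in L^2_+$. Then $W-J\in L^2$ and
\begin{equation}\label{eq:gamma}
T_W\gamma=-\Pi(W-J).
\end{equation}
If $\vec u_0-\vec p\in H^\infty$, then $\gamma$ and $W-J$ belong to $H^\infty$, and $T_W^{-1}$ is bounded on every $H^k_+$.
\end{lemma}
\begin{proof}
Since $M+M^{-1}-2=2(u_0^3-1)$, finite mass means that $(1-M^{-1})e\in L^2(M)$. Let $\Gamma e$ be the orthogonal projection of this function onto $\cH$. For $f\in\dom X$, by \eqref{eq:meanzero},
\[
\scpr{(X-z)f}{r_ze}_M=\int\scpr{Mf}e=\int\scpr{(M-1)f}e=\scpr f{\Gamma e}_M .
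\]
So $(X^\dagger-\bar z)r_ze=\Gamma e$, and applying $\cV_0$ gives $(A-\bar z)(r_zGe)=G\Gamma e$. By \eqref{eq:Ax} this means $G=G_\infty+G\Gamma$ with a constant matrix $G_\infty$. Along some sequence $x_n\to\infty$ we have both $G\to G_\infty$ and $G^*G\to1$. So $G_\infty$ is unitary, and we normalize it to $1$. Then $\gamma:=G\Gamma\in L^2_+$.

As $W=GJG^*$ is bounded, $|W-J|\aleq|\gamma|$. For $f\in\dom X$, by \eqref{eq:GWG} and by \eqref{eq:meanzero} in $\cH$ and in $L^2_+$,
\[
\int\scpr{Gf}{(WG-J)e}=\int\scpr{Jf}e-\int\scpr{Gf}{Je}=0 .
\]
Hence $WG-J=(W-J)+W\gamma$ is orthogonal to $L^2_+$, which is \eqref{eq:gamma}.

For the last claim, let $N$ be a matrix function that is bounded together with all its derivatives, and suppose $T_N$ is invertible. Conjugation with translations produces the family $T_{N(\cdot+h)}^{-1}$, which is smooth in $h$ in operator norm. So $T_N^{-1}$ is bounded on each $H^k_+$. We apply this first to the uniformly positive $N=M$. Since $T_M\Gamma=\Pi(M-1)$, we get $\Gamma\in H^\infty$. From $G(1-\Gamma)=1$ and $|\det G|=1$ it follows that $\gamma$ and $W-J$ are in $H^\infty$. Then we take $N=W$.
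\end{proof}

For the rest of the paper we identify $\cH$ with $L^2_+$ by means of $G$. Thus
\[
L=T_W,\qquad T=T_W^{-1},\qquad X_t^*=A_t:=A+tT,\qquad\cV_tA_t=A\cV_t .
\]
With $F:=(2\pi)^{-1/2}\Pi(W-J):\C^2\to L^2_+$, Lemma~\ref{la:comm} and \eqref{eq:gamma} give
\begin{equation}\label{eq:comm}
AL-LA=iFI_+,\qquad I_+L=JI_++F^*,\qquad\gamma=-\sqrt{2\pi}\,TF ,
\end{equation}
the first two on $\dom A$.

Green's formula \eqref{eq:green} is the same for $A_t$ as for $A$. Therefore $I_+\cV_t$ and $I_+$ differ by a constant unitary matrix, and we normalize $\cV_t$ by $I_+\cV_t=I_+$. By \eqref{eq:eval},
\begin{equation}\label{eq:V}
(\cV_tf)(z)=\frac1{i\sqrt{2\pi}}\,I_+(A+tT-z)^{-1}f,\qquad z\in\C_+ .
\end{equation}
In particular $t\mapsto\cV_t$ is weakly continuous. Being unitary, it is strongly continuous.

\begin{proposition}\label{pr:formula}
For all $t$ we have $\vec u(t)\in\cE_{\vec p}$ and
\begin{equation}\label{eq:formula}
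M_{\vec u(t)}=G_t^*G_t,\qquad G_t=1+\cV_t\gamma .
\end{equation}
\end{proposition}
\begin{proof}
In the present gauge \eqref{eq:k} reads $k=r_ze+r_z(\gamma e-tTk)$. Hence $I_+k=I_+(r_ze)$ and $(A_t-\bar z)k=\gamma e$. It follows that $I_+\cV_tk=I_+(r_ze)$ and $(A-\bar z)\cV_tk=\cV_t\gamma e$. By \eqref{eq:Ax} this gives $\cV_tk=r_z(1+\cV_t\gamma)e$, which is \eqref{eq:formula}.

The singular values $s_1,s_2$ of $G_t(x)$ satisfy $s_1s_2=1$ and $\Re\tr G_t\leq s_1+s_2$. Thus
\begin{equation}\label{eq:massbound}
|\psi(\vec u(t))|^2\leq2(u^3(t)-1)=(s_1-s_2)^2\leq2|G_t-1|^2 ,
\end{equation}
and the mass is finite.
\end{proof}

\section{A priori estimates: Proof of Theorems~\ref{th:reg} and \ref{th:wp}}\label{s:apriori}
On $H^s_+$ we use the norm $\|f\|_{H^s}^2=\int_0^\infty(1+\xi)^{2s}|\hat f|^2$. The main estimate is the following.

\begin{proposition}\label{pr:apriori}
Let $\vec u_0-\vec p\in H^\infty$. For every integer $n\geq0$ and every $t_0>0$,
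\[
\sup_{|t|\leq t_0}\|\cV_tf\|_{H^{n/2}}\aleq_{n,t_0,\vec u_0}\|f\|_{H^{n/2}} .
\]
\end{proposition}
\begin{proof}
The case $n=0$ is unitarity. We assume the estimate for $n$ and prove it for $n+1$. By density we may take $\hat f\in C_c^\infty([0,\infty))$.

Set $\phi=\cV_tf$ and $f(\tau)=e^{-i\tau A_t}f$ for $\tau\geq0$. The operator $-iA$ generates the left shift in $\xi$ on each $H^k_+$, and $T$ is bounded there. So $f(\tau)$ is $C^1$ with values in $H^k_+$, and $Af(\tau)\in H^k_+$. Since $\cV_tf(\tau)=e^{-i\tau A}\phi$,
\begin{equation}\label{eq:tail}
m(\tau):=\|f(\tau)\|_{L^2}^2=\int_\tau^\infty|\hat\phi|^2,\qquad I_+f(\tau)=\hat\phi(\tau).
\end{equation}
So regularity of $\phi$ amounts to decay of $m$.

\underline{A monotonicity formula.} For $k\geq0$ let
\[
q_k(\tau)=\scpr{\Ds kf(\tau)}{f(\tau)}+\scpr{\Ds kLf(\tau)}{Lf(\tau)}\geq0 .
\]
By \eqref{eq:comm} and $LT=1$,
\[
\partial_\tau f=-iAf-itTf,\qquad\partial_\tau(Lf)=-iA(Lf)-itf-FI_+f .
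\]
For $k\geq1$, integration by parts in $\xi$ gives $2\Re\scpr{-iAg}{\Ds kg}=-k\scpr{\Ds{k-1}g}g$. Therefore
\begin{equation}\label{eq:mono}
\begin{split}
q_k'&=-k\,q_{k-1}+R_k,\\
R_k&=2t\Im\scpr{\Ds k(T-L)f}f-2\Re\scpr{\Ds kFI_+f}{Lf}.
\end{split}
\end{equation}
The point of using both terms in $q_k$ is that $T$ appears only through $T-L=(1-L^2)T$.

We have $1-L^2=H^*H$ with the Hankel operator $H=(1-\Pi)W$. On the Fourier side $H^*$ has the kernel $(2\pi)^{-1/2}\widehat{(W-J)}(\xi+\xi')$ for $\xi,\xi'>0$. So $\Ds kH^*$ is Hilbert--Schmidt, and $\mathcal K_k:=\Ds k(T-L)$ is compact on $L^2_+$.

\underline{The error term.} By strong continuity of $\cV_t$, the set
\[
\{\cV_t\mathcal K_k^*g:\ \|g\|_{L^2}\leq1,\ |t|\leq t_0\}
\]
is precompact. Hence for each $\eps>0$ there is an $N$ with $\|\mathcal K_k\cV_t^*1_{\Dso>N}\|\leq\eps$ for all $|t|\leq t_0$. Splitting $\cV_tf(\tau)$ at frequency $N$ gives
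\[
\|\mathcal K_kf(\tau)\|_{L^2}\leq\eps\,m(\tau)^{\frac12}+\|\mathcal K_k\|\Big(\int_\tau^{\tau+N}|\hat\phi|^2\Big)^{\frac12}.
\]
We combine this with \eqref{eq:tail} and Young's inequality. For every $\eps>0$ there are then $N$ and $C_\eps$ such that for $1\leq k\leq n+1$ and $|t|\leq t_0$,
\begin{equation}\label{eq:error}
|R_k(\tau)|\leq\eps\,m(\tau)+C_\eps\Big(|\hat\phi(\tau)|^2+\int_\tau^{\tau+N}|\hat\phi|^2\Big).
\end{equation}

\underline{Conclusion.} Multiply \eqref{eq:mono} by $(1+\tau)^j$ and integrate over $[0,S]$. The boundary term at $S$ has a good sign, so
\[
k\int_0^S(1+\tau)^jq_{k-1}\leq q_k(0)+j\int_0^S(1+\tau)^{j-1}q_k+\int_0^S(1+\tau)^j|R_k| .
\]
We apply this successively with $(j,k)=(n,1),(n-1,2),\dots,(0,n+1)$. Using $m\leq q_0$ and \eqref{eq:error}, we arrive at
\[
\int_0^S(1+\tau)^nm\leq C\|f\|_{H^{(n+1)/2}}^2+C\eps\int_0^S(1+\tau)^nm+CC_\eps(1+N)\|\phi\|_{H^{n/2}}^2 ,
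\]
with $C$ independent of $\eps$ and $S$. Choose $\eps$ with $C\eps\leq\frac12$, absorb the middle term and let $S\to\infty$. By \eqref{eq:tail},
\[
\|\phi\|^2_{H^{(n+1)/2}}=m(0)+(n+1)\int_0^\infty(1+\tau)^nm ,
\]
and the induction hypothesis finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:reg}]
\underline{Existence.} By Lemma~\ref{la:G} and Proposition~\ref{pr:apriori}, $\cV_t\gamma$ is bounded in every $H^k$, locally uniformly in $t$. It is continuous in $L^2$, hence in every $H^k$. By \eqref{eq:formula} we have $\vec u-\vec p\in C(\R,H^k)$ for all $k$. By Proposition~\ref{pr:flow} the map $\vec u$ solves \eqref{eq:hwm}, and the equation gives smoothness in time.

\underline{Uniqueness.} Let $\vec u,\tilde{\vec u}$ be two solutions in the stated class, and $\vec w=\vec u-\tilde{\vec u}$. Then $\partial_t\vec w=\vec w\wedge_\eta\Dso\vec u+\tilde{\vec u}\wedge_\eta\Dso\vec w$, and
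\[
\frac d{dt}\int\scpr{\vec w}{\vec w}_\eta=2\int\det(\vec w,\tilde{\vec u},\Dso\vec w)=\sum_{i,j,k}\epsilon_{ijk}\int w^i\,[\tilde u^j,\Dso]w^k .
\]
By Calder\'on's commutator estimate \cite{Ca65} this is $O(\|\partial_x\tilde{\vec u}\|_{L^\infty}\|\vec w\|_{L^2}^2)$. Both maps are bounded, so $\scpr{\vec w}{\vec w}_\eta=2(\cosh\dist(\vec u,\tilde{\vec u})-1)$ is comparable to $|\vec w|^2$. Gronwall's lemma gives $\vec w=0$.

\underline{Boundedness.} If $\vec u_0-\vec p$ is Schwartz, then $\mathsf b=M^{-1}[M,\Pi]$ is of trace class at $t=0$. Indeed, by Peller's theorem \cite{Pe03} Hankel operators with symbol in $\dot B^1_{1,1}(\R)$ are of trace class. By \eqref{eq:block} the trace norm of $\mathsf b$ is $2\Tr\sqrt{T^2-1}$, and this is independent of $t$ by Proposition~\ref{pr:gauge}.

At time $t$, the operator $M^{1/2}\mathsf bM^{-1/2}$ on $L^2$ has a continuous kernel. Its value on the diagonal is $\frac i{2\pi}M^{-1/2}(\partial_xM)M^{-1/2}$. This matrix has trace zero, and by \eqref{eq:dist} its trace norm is $\frac1\pi\scpr{\partial_x\vec u}{\partial_x\vec u}_\eta^{1/2}$. The integral of this quantity is at most the trace norm of the operator. To see this, average the singular value expansion of the kernel over $[x,x+\eps]^2$ and use Fatou's lemma. Hence
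\[
\int_\R\scpr{\partial_x\vec u(t)}{\partial_x\vec u(t)}_\eta^{1/2}\,dx\leq2\pi\Tr\sqrt{T^2-1}\qquad\text{for all $t$}.
\]
So $\vec u(t)$ is a closed curve through $\vec p$ whose length is bounded uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wp}]
The flow $\Phi$ has the stated properties by Propositions~\ref{pr:gauge} and~\ref{pr:flow}, and we have just seen that it extends the smooth solutions. It is the only continuous extension because smooth data are dense, by Lemma~\ref{la:compact}.
\end{proof}

\section{Soliton resolution: Proof of Theorem~\ref{th:res}}\label{s:res}
We keep the setting of Section~\ref{s:mass}. By \eqref{eq:trace} the spectrum of $T$ outside $\{\pm1\}$ consists of isolated eigenvalues $v_j$ with $|v_j|>1$ and finite multiplicities $m_j$, and
\begin{equation}\label{eq:sumrule}
E(\vec u_0)=\pi\sum_jm_j(v_j^2-1).
\end{equation}
Let $\fh_j$ be the eigenspaces and $P_j$ the orthogonal projections onto them. On $\fh_j$ we have $L=\mu_j:=1/v_j$.

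\begin{lemma}\label{la:eigen}
We have $\fh_j\subset\dom A$. The operators $A_j:=P_jA|_{\fh_j}$ and $I_j:=I_+|_{\fh_j}$ satisfy
\begin{equation}\label{eq:Aj}
A_j-A_j^*=-iI_j^*I_j,\qquad P_j\gamma=-\sqrt{2\pi}\,I_j^*(1-v_jJ).
\end{equation}
All eigenvalues of $A_j$ lie in the open lower half-plane. The range of $I_j$ is spanned by a unit vector $c_j$ with $\scpr{Jc_j}{c_j}=\mu_j$. Finally, $\gamma=\sum_jP_j\gamma$.
\end{lemma}
\begin{proof}
Equip $\dom A$ with the graph norm. By \eqref{eq:comm}, the isomorphism $A-i:\dom A\to L^2_+$ conjugates $L|_{\dom A}$ to a finite rank perturbation of $L$. For $\zeta$ on a small circle around $\mu_j$, the operator $L-\zeta$ on $\dom A$ is thus injective and Fredholm of index zero, hence invertible. So the Riesz projection $P_j$ preserves $\dom A$. Since $\dom A$ is dense and $\fh_j$ has finite dimension, $\fh_j\subset\dom A$.

The first formula in \eqref{eq:Aj} is \eqref{eq:green}. By \eqref{eq:comm} we have $F^*=(\mu_j-J)I_j$ on $\fh_j$. That is, $P_jF=I_j^*(\mu_j-J)$, which gives the second formula. Compressing $AL-LA=iFI_+$ to $\fh_j$ yields $I_j^*(\mu_j-J)I_j=0$. So $\ran I_j$ is isotropic for the nondegenerate form $\mu_j-J$ on $\C^2$, and has dimension at most one.

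By \eqref{eq:Aj} the eigenvalues of $A_j$ have imaginary part $\leq0$. Suppose $A_jf=af$ with $a\in\R$. Then $I_+f=0$, so $LAf=ALf=\mu_jAf$. Hence $Af\in\fh_j$ and $Af=af$. By \eqref{eq:Ax} this says $(x-a)f=0$, so $f=0$. In particular $A_j$ is not self-adjoint, and $I_j\neq0$.

It remains to show that the columns of $\gamma$ are orthogonal to $\ker(T\mp1)$. If $Lf=\pm f$ then $Wf=\pm f$, because $W$ is unitary. So $(W-J)f=(\pm1-J)f\in L^1\cap L^2_+$. The Fourier transform of this function is continuous and vanishes on the negative half-line, so its integral is zero. Thus $F^*f=0$, and we conclude with the last formula in \eqref{eq:comm}.
\end{proof}

For $f\in\fh_j$ set
\[
(\Omega_jf)(z):=\frac1{i\sqrt{2\pi}}\,I_j(A_j-z)^{-1}f .
\]
The Fourier transform of $\Omega_jf$ is $I_je^{-i\xi A_j}f$ for $\xi>0$. By \eqref{eq:Aj} its squared modulus is $-\partial_\xi\|e^{-i\xi A_j}f\|^2$, and $e^{-i\xi A_j}\to0$ as $\xi\to\infty$. So $\Omega_j:\fh_j\to L^2_+$ is an isometry.

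\begin{lemma}\label{la:limit}
For $f\in\fh_j$ we have $(\cV_tf)(\cdot+v_jt)\to\Omega_jf$ in $L^2$ as $t\to\pm\infty$.
\end{lemma}
\begin{proof}
Fix $z\in\C_+$ and let $S_t=I_+(A+t(T-v_j)-z)^{-1}$. By \eqref{eq:V} we have $S_tf=i\sqrt{2\pi}(\cV_tf)(z+v_jt)$ for all $f\in L^2_+$. So $S_t$ is bounded uniformly in $t$. For $h\in\dom A$,
\[
tS_t(T-v_j)h=I_+h-S_t(A-z)h=O(1).
\]
By density, $S_t\to0$ strongly on $\overline{\ran(T-v_j)}=\fh_j^\perp$.

For $f\in\fh_j$ let $g=(A_j-z)^{-1}f$. Then $(A+t(T-v_j)-z)g=f+(1-P_j)Ag$, and so $S_tf\to I_+g$. This is pointwise convergence in $\C_+$, hence weak convergence in $L^2_+$. The convergence is strong because $\cV_t$ and $\Omega_j$ are isometries.
\end{proof}

\begin{lemma}\label{la:profile}
Let $\gamma_j:=\Omega_jP_j\gamma$. Then $(1+\gamma_j)^*(1+\gamma_j)=M_{\vec Q_j}$ for a soliton $\vec Q_j$ of velocity $v_j$ and degree $m_j$, with $\vec Q_j(\infty)=\vec p$.
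\end{lemma}
\begin{proof}
Write $c=c_j$ and $v=v_j$. Since $\ran I_j=\C c$,
\[
\Theta_0(x):=1+iI_j(A_j-x)^{-1}I_j^*=1+(B(x)-1)cc^*
\]
for a scalar function $B$. Taking determinants and using \eqref{eq:Aj}, we find $B(x)=\det(A_j^*-x)/\det(A_j-x)$. This is a Blaschke product of degree $m_j$ with $B(\infty)=1$. In particular $\Theta_0(x)$ is unitary for real $x$.

Let $P_c=v\,cc^*J$. As $\scpr{Jc}c=1/v$, this is the $J$-orthogonal projection onto $\C c$. So $\Theta:=1+(B-1)P_c$ satisfies $\Theta^*J\Theta=J$. By \eqref{eq:Aj},
\[
1+\gamma_j=1+(B-1)(cc^*-P_c)=\Theta_0\Theta^{-1},
\]
and hence $J(1+\gamma_j)^*(1+\gamma_j)=\Theta J\Theta^{-1}$.

Choose $g\in SU(1,1)$ mapping $\C c$ to the first coordinate axis if $v>0$, and to the second if $v<0$. Then $g\Theta g^{-1}$ is $\diag(B,1)$ or $\diag(1,B)$, respectively. Write $gJg^{-1}=U_{\vec a}$. From $\tr(P_cJ)=v$ we get $a^3=|v|$. Conjugating $U_{\vec a}$ with the diagonal matrix multiplies $a^1+ia^2$ by $\bar B$ or by $B$, respectively. Up to a unimodular constant in $B$, the result is \eqref{eq:soliton}.
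\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:res}]
The identity $E(\vec u_0)=\sum_jE(\vec Q_j)$ follows from \eqref{eq:sumrule} and Lemma~\ref{la:profile}. By \eqref{eq:formula} and Lemmas~\ref{la:eigen} and~\ref{la:limit},
\begin{equation}\label{eq:Gres}
\lim_{t\to\pm\infty}\Big\|G_t-1-\sum_{j\leq n}\gamma_j(\cdot-v_jt)\Big\|_{L^2}^2=\sum_{j>n}\|\gamma_j\|_{L^2}^2\xrightarrow{n\to\infty}0 .
\end{equation}
The velocities are distinct, so $G_t(\cdot+v_jt)\to1+\gamma_j$ in $L^2_{loc}$. Therefore $\vec u(t,\cdot+v_jt)\to\vec Q_j$ locally in measure.

\underline{Convergence in $\dot H^{1/2}$.} For a map $\vec w$ into $\Hy^2$ set
\[
\rho_{\vec w}(x,y)=\frac{\cosh\dist(\vec w(x),\vec w(y))-1}{2\pi|x-y|^2},\qquad\delta_{\vec w}(x,y)=\frac{\psi(\vec w(x))-\psi(\vec w(y))}{x-y}.
\]
Since $\psi$ is $1$-Lipschitz, $|\delta_{\vec w}|^2\leq4\pi\rho_{\vec w}$.

For fixed $n$ and $R$, the squares $\Lambda_j=[v_jt-R,v_jt+R]^2$ with $j\leq n$ are disjoint for large $|t|$. In the frame of $\Lambda_j$, the density $\rho_{\vec u(t)}$ converges locally in measure to $\rho_{\vec Q_j}$. Its total integral is $\sum_j\iint\rho_{\vec Q_j}$. By Fatou's lemma, applied with arbitrarily large $n$ and $R$, there is no room for any excess, and
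\[
\iint_{\Lambda_j}\rho_{\vec u(t)}\to\iint_{[-R,R]^2}\rho_{\vec Q_j}\qquad\text{for all $j$ and $R$}.
\]
By Scheff\'e's lemma the densities converge in $L^1$ on each square. By Vitali's theorem, $\delta_{\vec u(t)}$ then converges to $\delta_{\vec Q_j}$ in $L^2$ on each square.

Outside the first $n$ squares, the integral of $\rho_{\vec u(t)}$ tends to $\sum_{j>n}E(\vec Q_j)+o(1)$, where $o(1)\to0$ as $R\to\infty$. Letting $R\to\infty$ we obtain
\[
\limsup_{t\to\pm\infty}\Big\|\delta_{\vec u(t)}-\sum_{j\leq n}\delta_{\vec Q_j(\cdot-v_jt)}\Big\|_{L^2(\R^2)}^2\leq4\pi\sum_{j>n}E(\vec Q_j).
\]
This is the claimed convergence in $\dot H^{1/2}$.

\underline{Convergence in $L^2$.} We repeat the argument on the intervals $[v_jt-R,v_jt+R]$, with $|G_t-1|^2$ in place of $\rho_{\vec u(t)}$ and $\psi(\vec u(t))$ in place of $\delta_{\vec u(t)}$. The domination is \eqref{eq:massbound}, and the total integral is $\sum_j\|\gamma_j\|_{L^2}^2$.
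\end{proof}

\appendix

\section{Shifts and Toeplitz operators}\label{s:hardy}
The first lemma combines the Wold--von Neumann decomposition with the Brown--Halmos characterization of Toeplitz operators, see \cite{RR85}.

\begin{lemma}\label{la:shift}
Let $Y$ be a closed, densely defined symmetric operator in a Hilbert space $\cH$. Assume that $Y+i$ is onto and that $\ran(Y-i)$ has codimension two. Let $Z=(Y-i)(Y+i)^{-1}$ and $\cH_\infty=\bigcap_n\ran Z^n$. Then $\cH_\infty$ reduces $Y$ and $Z$, and on it $Y$ is self-adjoint and $Z$ is unitary.

If $\cH_\infty=\{0\}$, there is a unitary $\cV:\cH\to L^2_+$ taking $Y$ to multiplication by $x$. It takes every bounded $L$ with $Z^*LZ=L$ to a Toeplitz operator $T_W$, whose symbol satisfies $\|W(x)\|\leq\|L\|$ a.e. A compact Toeplitz operator has symbol zero.
\end{lemma}

On $L^2_+$, the adjoint $A$ of multiplication by $x$ is given by $\widehat{Af}=i\hat f'$, with domain $\{f:\hat f\in H^1(0,\infty)\}$. For $f\in\dom A$ set $I_+f=\hat f(0+)$. The semigroup $e^{-i\tau A}$ is the left shift in $\xi$. Integration by parts gives, for $f,g\in\dom A$,
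\begin{gather}
Af=xf-\tfrac i{\sqrt{2\pi}}I_+f,\label{eq:Ax}\\
\scpr{Af}g-\scpr f{Ag}=-i\scpr{I_+f}{I_+g}.\label{eq:green}
\end{gather}
For $f\in L^2_+$ and $z\in\C_+$ we have $(A-z)^{-1}f=\frac{f-f(z)}{x-z}$, and so
\begin{equation}\label{eq:eval}
f(z)=\tfrac1{i\sqrt{2\pi}}I_+(A-z)^{-1}f .
\end{equation}
The next identities are of the kind used in \cite{Ge23,GL25}.

\begin{lemma}\label{la:comm}
Let $W$ be Hermitian with $V:=W-J\in L^2\cap L^\infty$, and let $Fe=(2\pi)^{-1/2}\Pi(Ve)$. Then $T_W$ maps $\dom A$ to itself, and on $\dom A$
\[
AT_W-T_WA=iFI_+,\qquad I_+T_W=JI_++F^* .
\]
\end{lemma}
\begin{proof}
For $\xi>0$ we have $\widehat{T_Vf}(\xi)=(2\pi)^{-1/2}(\hat V*\hat f)(\xi)$. The distributional derivative of $\hat f$ on $\R$ is $\hat f'1_{\xi>0}+I_+f\,\delta_0$, which gives the first formula. The value at $\xi=0$ is $(2\pi)^{-1/2}\int Vf=F^*f$, which gives the second.
\end{proof}

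\section{Compactness and density in the energy space}

\begin{lemma}\label{la:compact}
A sequence in $\cE$ that is bounded in $L^1(\nu)$ and has bounded energy is precompact in $L^1(\nu)$. Smooth maps equal to $\vec p$ outside a compact set are dense in $\cE$.
\end{lemma}
\begin{proof}
We work on the circle, with $\vec p=(0,0,1)$. Since $\psi$ is $1$-Lipschitz and $u^3=\cosh|\psi(\vec u)|$, the sequence $\psi(\vec u_n)$ is bounded in $H^{1/2}$. By Rellich's theorem a subsequence converges a.e. By Trudinger's embedding $H^{1/2}\subset\exp L^2$, the sequence $\vec u_n$ is bounded in $L^2(\nu)$. So the subsequence converges in $L^1(\nu)$.

As for density, the nearest point projection onto a ball of radius $R$ around $\vec p$ is $1$-Lipschitz. Letting $R\to\infty$, dominated convergence shows that bounded maps are dense. For bounded $\vec u$ we have $(u^1,u^2)\in H^{1/2}\cap L^\infty$. Points have zero $H^{1/2}$-capacity. So this pair is the $H^{1/2}$-limit of uniformly bounded smooth pairs that vanish near the point $\infty$. These define maps into $\Hy^2$. Their energies converge by Vitali's theorem, because on bounded sets $\cosh\dist(\vec a,\vec b)-1\aleq|a^1-b^1|^2+|a^2-b^2|^2$.
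\end{proof}

\end{document}
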